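\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\1{{\mathbf 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine the global behavior of isotropic solutions to the kinetic wave equations associated with quasilinear Schr\"odinger models in three dimensions. Let $\beta\in[0,1]$ be the order of the derivatives in the nonlinearity. A nonzero, nonnegative, rapidly decaying datum of any size has a global strong solution if and only if $\frac14\le\beta\le\frac23$.

For $\frac23<\beta<1$ we continue the solution past blow-up by vanishing viscosity. We prove that all of its energy is dissipated, and that it obeys the Kolmogorov--Zakharov law $|k|^{-3-3\beta}$ with an explicit constant. The main tool is a sharp weighted $L^2$ inequality for three-wave interactions.
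\end{abstract}

\title[Global regularity and the Kolmogorov--Zakharov law]{On global regularity and the Kolmogorov--Zakharov law for quasilinear kinetic wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Context}
The central prediction of wave turbulence is that energy flows to high frequencies along a universal power law, the Kolmogorov--Zakharov (KZ) spectrum \cite{ZLF,Na}. When this power law has finite energy at infinity, a freely evolving solution is expected to blow up. It should then lose energy even as viscosity tends to zero, and carry a KZ tail whose amplitude is fixed by the rate of loss.

For the cubic Schr\"odinger equation, the kinetic equation is now justified for as long as its solution is smooth \cite{DH}. This leaves two questions about kinetic equations themselves: when do smooth solutions last forever, and does the KZ spectrum appear when they do not? We answer them, in the isotropic setting, for the quasilinear models whose local theory was studied by I.~Ampatzoglou and T.~L\'eger \cite{AL}.

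\subsection{The model}
\subsubsection{Definition}
For $0\le\beta\le1$, the equation
$i\partial_tu+\Delta u=|\nabla|^\beta\big(\big||\nabla|^\beta u\big|^2|\nabla|^\beta u\big)$
in three dimensions formally leads to
\begin{equation}\label{KWE}
\partial_tf_1=\int_{\R^9}\prod_{i=1}^4|k_i|^{2\beta}\,
f_1f_2f_3f_4\Big(\frac1{f_1}+\frac1{f_2}-\frac1{f_3}-\frac1{f_4}\Big)\delta(\Sigma)\delta(\Omega)\,dk_2dk_3dk_4 .
\end{equation}
Here $f_i=f(t,k_i)$, $\Sigma=k_1+k_2-k_3-k_4$ and $\Omega=|k_1|^2+|k_2|^2-|k_3|^2-|k_4|^2$. All solutions in this paper are nonnegative and isotropic.

\subsubsection{Prior works}
In \cite{AL}, equation \eqref{KWE} is shown to be locally well-posed in weighted $L^\infty$ spaces for $\beta\le\frac14$ and ill-posed for $\beta>\frac14$. See \cite{GIT} for $\beta=0$ and \cite{Zhu} for other dispersion relations.

The closest work to ours is by S.~Luo and J.-G.~Liu \cite{LL}. They construct global isotropic measure solutions for $0<\beta\le\frac34$, and prove that those with absolutely continuous data form a condensate exactly when $\beta<\frac14$. They also announce a forthcoming proof that their solutions conserve energy for $\beta\le\frac23$, and lose energy for suitable data when $\frac23<\beta\le\frac34$. The value $\frac23$ thus already appears in \cite{LL}.

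For $\beta=0$, weak solutions and condensation were studied by M.~Escobedo and J.J.L.~Vel\'azquez \cite{EV}. Transfer of energy to infinity has been proved in infinite time for 4-wave equations \cite{EV,ST1}, and in finite time for 3-wave and mixed equations \cite{SoT,ST2}. The stability of the inverse cascade KZ spectrum for $\beta=0$ is treated in \cite{CDG,Wang}. We know of no earlier proof that an exact KZ law emerges from arbitrary isotropic data in a 4-wave equation.

\subsection{Results}
\subsubsection{Statement}
Throughout, the datum $f_0$ is isotropic, nonnegative, nonzero, bounded and rapidly decaying.

\begin{theorem}\label{thm:A}
Let $0\le\beta\le1$. Equation \eqref{KWE} has a unique maximal strong solution, in the sense of Definition \ref{def:strong}. It is global if and only if $\frac14\le\beta\le\frac23$.
\end{theorem}

Our main result describes what follows blow-up. Its precise form is Theorem \ref{thm:KZ}.

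\begin{theorem}\label{thm:B}
Let $\frac23<\beta<1$, and add a viscous term $-\eta|k|^2f$ to \eqref{KWE}. As $\eta\to0$ the solutions converge along subsequences, and every limit $f$ is a global solution of \eqref{KWE} extending the strong one. Its energy $E(t)$ is absolutely continuous and tends to $0$. In the sense of averages over shells,
\[
f(t,k)\sim C_\beta\left(\frac{-E'(t)}{\int|k'|^{2\beta}f(t,k')\,dk'}\right)^{1/2}|k|^{-3-3\beta}\qquad\text{as }|k|\to\infty,
\]
where $C_\beta>0$ is explicit and depends only on $\beta$.
\end{theorem}

A constant energy flux does not by itself force a power law: coagulation equations can have oscillating constant flux solutions \cite{FLNV}. We exclude such behavior by showing that $\int|k|^{5+3\beta}f^2dk$ is a Lyapunov functional up to lower order terms. It stays bounded through blow-up, and its dissipation controls the distance to the KZ spectrum at every scale.

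\subsubsection{Physical interpretation}
\begin{remark}
Dimensional analysis predicts the spectrum $|k|^{-3-8\beta/3}$, an amplitude proportional to the cube root of the flux, and a change of capacity at $\beta=\frac34$; see \cite{AL}. On that spectrum $\int|k|^{2\beta}f$ diverges at the origin. The true cascade is therefore mediated by long waves, which turn quartets into triads. This is how a condensate acts in \cite{DNPZ,KV}, and it explains the exponent, the square root and the threshold $\frac23$.
\end{remark}

\begin{remark}
Except for its left endpoint, the globally regular range lies inside the ill-posed range of \cite{AL}. There is no conflict. That result concerns continuity in one space $\langle k\rangle^{-M}L^\infty$, for data with exactly this decay, whereas we work in the intersection of these spaces.
\end{remark}

\begin{remark}
Isotropy is essential to our proofs. We do not claim that the continuation past blow-up is unique.
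\end{remark}

\subsection{Parametrization}
We regard $f$ as a function of $x=|k|^2$ and set
\[
g=\sqrt x\,f,\qquad F=x^\beta f,\qquad N_s=\int_0^\infty x^sg\,dx,\qquad E=N_1 .
\]
After angular integration (see \cite[Section 3]{AL}) and a constant rescaling of time, the equation with viscosity $\eta\in[0,1]$ is
\begin{equation}\label{iso}
\partial_tf_1=\frac1{\sqrt{x_1}}\iint W\,(f_2f_3f_4+f_1f_3f_4-f_1f_2f_3-f_1f_2f_4)\,dx_3dx_4-\eta x_1f_1 .
\end{equation}
Here $x_2=x_3+x_4-x_1$, all $x_i$ are positive, and $W=(x_1x_2x_3x_4)^\beta\min_i\sqrt{x_i}$.

We write \eqref{iso} as $\partial_tf=\mathcal G-(\nu+\eta x)f$, where $\mathcal G\ge0$ is the contribution of $f_2f_3f_4$. With $d=y-z$,
\begin{equation}\label{nu}
\nu(x)=2x^{\beta-\frac12}\iint_{z<y}L\,F(y)F(z)\,dydz,
\end{equation}
\[
L=(x+d)^\beta\min(x,z)^{\frac12}+(x-d)_+^\beta\min(x-d,z)_+^{\frac12}-(y+z-x)_+^\beta\min(x,z,y+z-x)_+^{\frac12}.
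\]
In particular
\begin{equation}\label{nucrude}
|\nu(x)|\lesssim x^\beta\iint(x+y)^\beta F(y)F(z)\,dydz .
\end{equation}
Symmetrizing, and then ordering the three arguments of $f$, gives the weak form
\begin{equation}\label{weak}
\begin{aligned}
\frac d{dt}\int\varphi g+\eta\int x\varphi g
&=\iiint Wf_2f_3f_4(\varphi_1+\varphi_2-\varphi_3-\varphi_4)\\
&=2\iiint_{z<y<x}(xy)^{\beta-\frac12}z^\beta H_\varphi\,g(x)g(y)g(z),
\end{aligned}
\end{equation}
where
\begin{gather*}
H_\varphi=(x+d)^\beta a-(x-d)^\beta a'+(y+z-x)_+^{\beta+\frac12}z^{-\frac12}a'',\\
a=\varphi(x+d)-\varphi(x)-\varphi(y)+\varphi(z),\qquad a'=\varphi(x)-\varphi(x-d)-\varphi(y)+\varphi(z),\\
a''=\varphi(x)+\varphi(y+z-x)-\varphi(y)-\varphi(z).
\end{gather*}

\subsection{Outline of the paper}
Theorem \ref{thm:A} is proved in Sections \ref{sec:gwp}, \ref{sec:low} and \ref{sec:high}, one for each range of $\beta$. Section \ref{sec:ineq} contains the sharp three-wave inequality, from which we derive the KZ law in Section \ref{sec:KZ}. The positivity of one Fourier transform is deferred to the appendix.

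\subsection{Notations}
The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on $\beta$ and on fixed exponents and test functions. In Sections \ref{sec:low}, \ref{sec:high} and \ref{sec:KZ} it may also depend on the datum. It never depends on $\eta$. We put $\langle x\rangle=1+|x|$.

\section{Global well-posedness for $\frac14\le\beta\le\frac23$}\label{sec:gwp}

\subsection{Preliminary results}
\begin{definition}\label{def:strong}
Let $\mathcal S$ be the set of functions $f\ge0$ on $(0,\infty)$ with $\langle x\rangle^Mf\in L^\infty$ for all $M$. A strong solution is a solution of the time-integrated equation \eqref{iso} with values in $\mathcal S$, each of these norms being locally bounded in time.
\end{definition}

For strong solutions, $N_0$ and $E$ are constant if $\eta=0$ and nonincreasing otherwise. The first part of the next lemma is the convexity property used in \cite{Lu,EV,LL}.

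\begin{lemma}\label{lem:H}
Let $z<y<x$. If $\varphi$ is convex, then
\begin{equation}\label{Hlow}
H_\varphi\ge x^\beta\big(\varphi(x+d)-2\varphi(x)+\varphi(x-d)\big),\qquad H_\varphi\ge\big((x+d)^\beta-(x-d)^\beta\big)a .
\end{equation}
If $\varphi=x^s$ with $s\ge2$, then $H_\varphi\lesssim x^{s+\beta-2}y^2$. If $\varphi=(x-R)_+$, then $H_\varphi\lesssim x^\beta\min(y,R)\1_{x>R/2}$.
\end{lemma}
\begin{proof}
Convexity gives $a\ge a'\ge0$ and $a''\ge0$, hence \eqref{Hlow}. For $\varphi=x^s$ we have $a-a'\lesssim x^{s-2}d^2$ and $a\lesssim x^{s-1}d$, and the last term of $H_\varphi$ is present only when $x<2y$. For $\varphi=x-\min(x,R)$, both $a$ and $a''$ are at most $\min(y,R)$, and they vanish when $x\le R/2$.
\end{proof}

\subsection{A priori bounds}
Set $\Lambda=N_{2\beta-1/2}^2$ if $\beta\le\frac12$, and $\Lambda=N_{3\beta-1}N_\beta$ if $\beta\ge\frac12$.

\begin{lemma}\label{lem:apriori}
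A strong solution satisfies $N_s'\le C_s\Lambda N_s$ for $s\ge2$, and $\|f(t)\|_\infty\le\|f_0\|_\infty\exp(C\int_0^t\Lambda)$. Every norm $\|\langle x\rangle^Mf(t)\|_\infty$ is bounded in terms of $f_0$, $t$ and $\int_0^t\Lambda$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:H},
\begin{equation}\label{moments}
N_s'+\eta N_{s+1}\lesssim\iiint_{z<y<x}x^{s+2\beta-\frac52}y^{\beta+\frac32}z^\beta ggg\le N_s\iint_{z<y}y^{3\beta-1}z^\beta gg\le\Lambda N_s .
\end{equation}
Next, restrict \eqref{iso} by symmetry to $x_4\le x_3$, where $x_1,x_2\le2x_3$. The bracket is at most $f_2f_4(\|f\|_\infty-f_1)+f_1f_3f_4$, and
\begin{equation}\label{rate}
\frac1{\sqrt{x_1}}\iint_{x_4\le x_3}Wf_3f_4\lesssim\iint_{x_3\ge x_1/2}x_3^{2\beta-\frac12}(x_1x_4)^{\beta-\frac12}\min(x_1,x_4)^{\frac12}g_3g_4\lesssim\Lambda .
\end{equation}
Indeed $x_1^{\beta-1/2}\min(x_1,x_4)^{1/2}$ is at most $x_4^\beta$ if $\beta\le\frac12$, and at most $(2x_3)^{\beta-1/2}x_4^{1/2}$ otherwise.

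Let $\tilde f=e^{-C\int\Lambda}f$ and let $A$ be its supremum for $t\le T$. Then $\partial_t\tilde f\le c(t,x)(A-\tilde f)$, with $c\ge0$ bounded for bounded $x$. Hence $A-\tilde f\ge(A-\|f_0\|_\infty)e^{-\int c}$. Since $\tilde f\le A/2$ for large $x$, this forces $A=\|f_0\|_\infty$.

Finally, $\partial_tf$ is at most $4\|f\|_\infty$ times the left side of \eqref{rate}. There a weight $\langle x_1\rangle^M$ can be moved onto $x_3$, which gives the last claim.
\end{proof}

\subsection{Strong solutions}
\begin{theorem}\label{thm:gwp}
For $f_0\in\mathcal S$, equation \eqref{iso} has a unique maximal strong solution. If its lifespan $T^*$ is finite, then $\int_0^{T^*}\Lambda=\infty$. The solution is global if $\frac14\le\beta\le\frac23$, and also if $\frac23<\beta<1$ and $\eta>0$.
\end{theorem}
\begin{proof}
\underline{Existence.} Multiply $W$ by $\1_{\max x_i\le n}$. This gives an ordinary differential equation in $L^\infty(0,n)$, which preserves nonnegativity. Lemma \ref{lem:apriori} holds uniformly in $n$. The only new case is $x\le n<x+d$, where the first term of $H_\varphi$ is absent and the second is nonpositive.

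Since $\Lambda\lesssim(\|f\|_\infty+N_0+N_2)^2$, all weighted norms of the solutions and of their time derivatives are bounded on an interval independent of $n$. A subsequence converges weakly-$*$ for every $t$. So do its tensor powers, and we can pass to the limit in \eqref{weak}. The continuation criterion follows from Lemma \ref{lem:apriori}.

\underline{Uniqueness.} We use a cancellation available for nonnegative solutions; compare \cite{PW,DIP} for water waves. Let $h$ be the difference of two solutions, $w=1+x^2$ and $\varphi=w\operatorname{sgn}h$. The difference of the cubic forms in \eqref{weak} is an average of their derivatives in the direction $h$, taken at convex combinations of the two solutions. Call $x$ the argument of $h$, and $y>z$ the other two arguments.

If $x\le4\langle y\rangle$, the kernel is $O(\sqrt x\langle y\rangle^6)$. Otherwise $x$ is $x_3$ or $x_4$, and $x_1=x\pm d$. Then $h(x)$ times the kernel is at most
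\[
2|h(x)|(xyz)^\beta\sqrt z\sum_\pm(x\pm d)^\beta\big(w(x\pm d)-w(x)+2w(y)\big)\lesssim|h(x)|\,x^{2\beta}\langle y\rangle^6 .
\]
For solutions with viscosities $\eta$ and $\eta'$ we obtain
\begin{equation}\label{stab}
\frac d{dt}\int w|h|\sqrt x\,dx\le C\int w|h|\sqrt x\,dx+C|\eta-\eta'|,
\end{equation}
with $C$ depending on finitely many weighted norms. Uniqueness follows.

\underline{Global existence.} If $\frac14\le\beta\le\frac23$, the moments in $\Lambda$ have orders in $[0,1]$, so $\Lambda\le(N_0+E)^2$. If $\frac23<\beta<1$, put $p=\frac{3\beta+1}2<2$. By \eqref{moments} and H\"older's inequality,
\[
N_2'+\eta N_3\lesssim N_\beta N_p^2\le N_\beta E^{3-p}N_3^{p-1}.
\]
For $\eta>0$ this bounds $N_2'$ from above, so $\Lambda$ is bounded on bounded intervals.
\end{proof}

\begin{lemma}\label{lem:pos}
A nonzero strong solution is positive almost everywhere at each time $t>0$. For every $R$ there is $c=c(t,R)>0$ with $f(t,x)\ge cx^\beta$ on $(0,R]$.
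\end{lemma}
\begin{proof}
By \eqref{nucrude} and Duhamel's formula, $f(t,x)\ge cf(t',x)$ for $t'\le t$ and bounded $t,x$. If $f>0$ on a set $U$, then $\mathcal G>0$ wherever the continuous function $\1_U*\1_U*\1_{-U}$ is positive. Taking $U$ of positive measure in a dyadic interval, we see that $f$ instantly becomes positive on an interval. An interval of positivity is then instantly tripled within $(0,\infty)$, and iteration proves the first claim.

Let $\tilde F=\min(F(t/2),1)$. For $x\le R$ and times in $[t/2,t]$,
\[
\mathcal G(x)\ge cx^\beta\iint_{[R,2R]^2}\tilde F(x_3)\tilde F(x_4)\tilde F(x_3+x_4-x)\,dx_3dx_4 .
\]
The integral is continuous and positive on $[0,R]$, which proves the second claim.
\end{proof}

\section{Blow-up for $0\le\beta<\frac14$}\label{sec:low}
For $\beta>0$ the next result is the counterpart, for strong solutions, of the condensation theorem of \cite{LL}. We give a short proof that also covers $\beta=0$.

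\begin{theorem}\label{thm:low}
If $0\le\beta<\frac14$ and $\eta=0$, every nonzero strong solution has $T^*<\infty$.
\end{theorem}
\begin{proof}
Suppose that $f$ is global. Put $\alpha=\frac12-2\beta>0$ and $m_r=\int_r^{2r}g$. Below, $r$, $\rho$ and $R$ are powers of $2$. Fix $R\ge E/N_0$, so that
\begin{equation}\label{half}
\sum_{r\le R}m_r(t)\ge N_0/2\qquad\text{for all }t .
\end{equation}
By Lemma \ref{lem:pos} and a shift in time, we may assume $f_0\gtrsim x^\beta$ on $(0,R]$.

\underline{Pairs of distinct frequencies.} Let $V=(z/y)^\beta(1-z/y)^2$, and let $U_\rho$ be the integral of $Vg(y)g(z)$ over $z<y$, $\rho<y<2\rho$. Apply \eqref{weak} and \eqref{Hlow} with $\varphi=e^{-x/\rho}$:
\[
\int_0^\infty\iint_{z<y,\ \rho<y<2\rho}Vg(y)g(z)\Big(\int_y^{2\rho}g\Big)dydz\,dt\lesssim\rho^{2\alpha}.
\]
The set of $y<2\rho$ where $\int_y^{2\rho}g\le\lambda$ has $g$-measure at most $\lambda$. Splitting $U_\rho$ accordingly and optimizing in $\lambda$, we get $\int_0^\infty U_\rho^2\,dt\lesssim\rho^{2\alpha}$.

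\underline{Local entropy.} For $r\le R$, let $\chi(x)=\chi_0(x/r)$, where $0\ne\chi_0\in C_c^\infty(\frac14,\frac12)$. Put $S_r=\int\chi^2\log f\,\sqrt x\,dx$. Jensen's inequality and the lower bound on $f_0$ give $S_r(T)-S_r(0)\lesssim r^{3/2}\log(2R/r)$. Expanding the squares and using the symmetries of $W$, one finds
\begin{multline*}
S_r'=\frac14\iiint Wf_1f_2f_3f_4\Big(\frac{\chi_1}{f_1}+\frac{\chi_2}{f_2}-\frac{\chi_3}{f_3}-\frac{\chi_4}{f_4}\Big)^2\\
+\frac12\iiint W(\chi_1-\chi_2)^2f_3f_4-\iiint W(\chi_1-\chi_3)^2f_2f_4 .
\end{multline*}
The second term is $\gtrsim r^{4\beta+1/2}m_r^2$, as we see by taking $x_3,x_4\in[r,2r]$. In the third, write $\{x_2,x_4\}=\{ry,rz\}$ with $z<y$ and integrate in $x_1$. The coefficient of $g_2g_4$ is then at most $Cr^{4\beta+1/2}$ times
\[
(yz)^{\beta-\frac12}\langle y\rangle^\beta\min(1,z)^{\frac12}\min(1,y-z)^2 .
\]
This is $O(y^{-\alpha})$ for $y\ge1$, and always $O(\langle y\rangle^3V)$. We split at $y=K\ge1$. For $T\ge1$ this gives
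\[
\frac1T\int_0^Tm_r^2\lesssim\frac{r^{2\alpha}\log(2R/r)}T+K^{-\alpha}+\frac{K^3}T\sum_{\rho\le Kr}\int_0^TU_\rho\lesssim K^{-\alpha}+K^4r^\alpha T^{-1/2}.
\]
For large $T$, choose $K=(r^\alpha T^{-1/2})^{-1/5}$. Then $\frac1T\int_0^Tm_r\lesssim(r^\alpha T^{-1/2})^{\alpha/10}$. Summing over $r\le R$ and letting $T\to\infty$ contradicts \eqref{half}.
\end{proof}

\section{Blow-up for $\frac23<\beta\le1$}\label{sec:high}
\subsection{Set-up}
In this section $\frac23<\beta\le1$. Ordering the variables as in \eqref{weak} gives
\begin{equation}\label{freq}
\iiint Wf_2f_3f_4\lesssim N_{2\beta-1/2}N_{\beta-1/2}N_\beta .
\end{equation}

\begin{definition}
An $L^1$ solution is a function $0\le g\in C([0,\infty);L^1)$, with $E$ bounded and $N_{2\beta-1/2}\in L^1_{\rm loc}$, that solves the time-integrated equation \eqref{iso} with $\eta=0$.
\end{definition}

For such solutions each term of the equation for $g$ is integrable in $x$, locally in time, by \eqref{freq}. Hence \eqref{weak} holds for bounded $\varphi$. The first claim of Lemma \ref{lem:pos} holds with the same proof. The next two subsections apply both to $L^1$ solutions and to global strong solutions with $\eta\ge0$.

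\subsection{Lower bound for the long waves}
For $z_0>0$, put $m_0(t)=\int_0^{z_0}z^\beta g(t,z)\,dz$.

\begin{lemma}\label{lem:long}
If $g(t_0)$ has positive mass in $(0,z_0/4)$, then for $t\ge t_0$
\[
m_0(t)\ge c\exp\Big(-\eta z_0t-C\int_{t_0}^tm_0\Big).
\]
In particular $\int_0^\infty m_0=\infty$ when $\eta=0$.
\end{lemma}
\begin{proof}
Consider $L$ in \eqref{nu}. If $z\ge4x$, then
$L\le\sqrt x\,[(x+d)^\beta+(x-d)_+^\beta-(d+7x)^\beta]\le0$.
If $z\le4x$, then $L\lesssim\sqrt z\,x^\beta$. This is clear for $y\le8x$. For $y>8x$ the second term of $L$ vanishes, and the other two carry the same minimum.

Therefore $\nu(x)\lesssim x^{2\beta-1/2}N_{\beta-1/2}\,m_0$ for $x\le z_0/4$. It remains to integrate $\partial_tf\ge-(\nu+\eta x)f$.
\end{proof}

\subsection{Bounds for the flux}
The energy flux $\Pi_R(t)\ge0$ is the last expression in \eqref{weak} with $\varphi=(x-R)_+$. Since $H_\varphi=0$ for affine $\varphi$,
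\begin{equation}\label{flux}
\frac d{dt}\int\min(x,R)g=-\Pi_R-\eta\int x\min(x,R)g,\qquad\int_0^\infty\Pi_R\,dt\le E(0).
\end{equation}
For $j\in\mathbb Z$, set
\[
M_j=2^{3\beta j/2}\int_{2^j}^{2^{j+1}}g,\qquad\theta=\frac{3\beta}2-1>0 .
\]
Let $R=2^j\ge2z_0$, $R<y<x<2R$ and $z<z_0$. Then $a=R-z\ge R/2$ and $d\ge R/2$, so $H_\varphi\gtrsim R^{\beta+1}$ by \eqref{Hlow}. Thus $\Pi_R\gtrsim m_0M_j^2$, and
\begin{equation}\label{M2}
\int_0^\infty m_0M_j^2\,dt\lesssim1\qquad\text{for }2^j\ge2z_0 .
\end{equation}

\subsection{Conclusion}
\begin{theorem}\label{thm:high}
Let $\frac23<\beta\le1$. The energy of any nonzero $L^1$ solution is nonincreasing and tends to $0$. In particular, for $\eta=0$ every nonzero strong solution has $T^*<\infty$.
\end{theorem}
\begin{proof}
Monotonicity follows from \eqref{flux} as $R\to\infty$. Let $z_0$ be any power of $2$. The energy $E_>$ above $2z_0$ is at most $2\sum_{2^j\ge2z_0}2^{-\theta j}M_j$, so $\int_0^\infty m_0E_>^2<\infty$ by \eqref{M2}. On the other hand $\int_0^\infty m_0=\infty$, by Lemmas \ref{lem:pos} and \ref{lem:long}. Hence $\liminf E_>=0$ and $\lim E\le2z_0N_0$. Now let $z_0\to0$.

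A global strong solution would be an $L^1$ solution with constant energy, which proves the last claim.
\end{proof}

Theorems \ref{thm:gwp}, \ref{thm:low} and \ref{thm:high} together prove Theorem \ref{thm:A}.

\section{A sharp inequality for three-wave interactions}\label{sec:ineq}
Let $\frac23\le\gamma<1$, and set
\begin{equation}\label{exps}
\delta=\frac{1-\gamma}2\in\Big(0,\frac16\Big],\qquad\sigma=3-3\delta,\qquad b=\sigma+1=\frac{5+3\gamma}2 .
\end{equation}
Put $k_\gamma(t)=(1+t)^\gamma+\operatorname{sgn}(1-t)|1-t|^\gamma$. For $G\in\mathcal S$, with $Z=X+Y$, define
\[
J_\gamma[G]=\iint_{X,Y>0}\Big[2X^bk_\gamma\Big(\frac YX\Big)G(X)^2G(Y)-(X^b+Y^b+Z^b)G(X)G(Y)G(Z)\Big]dXdY .
\]
We use the compensated spectrum $\mu(s)=e^{(2-\delta)s}G(e^s)$ and its averages
\[
\mu_\phi(s)=\int\phi(s'-s)\mu(s')\,ds' .
\]
The KZ spectrum corresponds to constant $\mu$.

\begin{theorem}\label{thm:J}
We have $J_\gamma[G]\ge0$. Moreover, if $\phi\in C_c^\infty(\R)$ and $\int\phi=0$, then
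\[
\int_\R|\mu_\phi|^3ds\le C_{\phi,\gamma}\,J_\gamma[G].
\]
\end{theorem}

\subsection{Decomposition of the integrand}
In this section we write $(X,Y)=e^s(x,y)$ with $x+y=1$, and $q=xy$. Let $\mu_0,\mu_1,\mu_2$ be the values of $\mu$ at $\log Z,\log X,\log Y$. Then
\begin{equation}\label{JI}
J_\gamma=\int_\R\int_0^1q^{\delta-2}I\,dxds,\qquad I=(\mu_1\mu_2-x^\sigma\mu_0\mu_2-y^\sigma\mu_0\mu_1)(x\mu_1+y\mu_2-\mu_0).
\end{equation}
To see this, expand $I$. In each term involving only two frequencies, take these two as variables of integration. Each term converges absolutely.

For a symmetric function $\Gamma$ of two variables, write $\Gamma_{ij}=\Gamma(\mu_i,\mu_j)$ and
\[
\mathcal B[\Gamma]=\Gamma_{12}-y\Gamma_{01}-x\Gamma_{02},\qquad\overline\Gamma(u)=\int_\R\Gamma(\mu(s),\mu(s-u))\,ds .
\]
With $t=e^{-u}$, put $q_+(u)=t/(1+t)^2$ and $q_-(u)=t(1-t)$. The substitutions $t=y/x$ and $t=x$ give, for any $\Theta\ge0$,
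\begin{equation}\label{transfer}
\begin{aligned}
\iint\frac{\Theta(q)}q\,\Gamma_{12}\,dxds&=2\int_0^\infty\Theta(q_+)\overline\Gamma\,du,\\
\iint\frac{\Theta(q)}q\,(y\Gamma_{01}+x\Gamma_{02})\,dxds&=2\int_0^\infty\Theta(q_-)\overline\Gamma\,du .
\end{aligned}
\end{equation}
We shall apply this to the two functions
\[
\Gamma(\mu,\mu')=\mu\mu'\big(\sqrt\mu-\sqrt{\mu'}\big)^2,\qquad\Gamma^*(\mu,\mu')=(\mu\mu')^{3/2}.
\]
Let $a_i=\sqrt{\mu_i}$, $D_i=\mu_i-\mu_0$, $A=x^\sigma-x^3$, $B=y^\sigma-y^3$, and
\begin{gather*}
P=xa_2D_1,\qquad Q=ya_1D_2,\qquad R=qa_0(D_2-D_1),\qquad S=P^2+Q^2+R^2,\\
N=\tfrac23(A+B)\mathcal B[\Gamma^*]-\mu_0(A\mu_2+B\mu_1)(xD_1+yD_2).
\end{gather*}
If $\sigma$ is replaced by $3$, comparing coefficients shows that $I$ becomes $S+q\mathcal B[\Gamma+2\Gamma^*]$. Since $1-x^\sigma-y^\sigma=3q-A-B$, it follows that
\begin{equation}\label{decomp}
I=S+N+q\,\mathcal B[\Gamma]+\tfrac23(1-x^\sigma-y^\sigma)\mathcal B[\Gamma^*].
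\end{equation}

\subsection{Estimating the first three terms}
Let $M=\max(P^2,Q^2,R^2)$.

\begin{lemma}\label{lem:point}
We have $q^2\Gamma_{ij}\le M$ for all $i\ne j$, and $N\ge-\frac12|R|(|P|+|Q|)-\frac12M$.
\end{lemma}
\begin{proof}
By continuity we may assume $a_i>0$. The first claim follows from the convex combinations
\begin{equation}\label{convex}
\begin{gathered}
a_0a_2(a_2-a_0)=\frac{a_0P/x+a_2R/q}{a_0+a_2},\qquad a_0a_1(a_1-a_0)=\frac{a_0Q/y-a_1R/q}{a_0+a_1},\\
a_1a_2(a_2-a_1)=\frac{a_2Q/y-a_1P/x}{a_1+a_2}.
\end{gathered}
\end{equation}
Next, $\mathcal B[\Gamma^*]=xa_2^3(a_1^3-a_0^3)+ya_1^3(a_2^3-a_0^3)$, and $\frac23(a_i^3-a_0^3)\ge a_0D_i$ by convexity. Inserting this in $N$ and rearranging gives
\[
N\ge(A+B)\big[Pa_0a_2(a_2-a_0)+Qa_0a_1(a_1-a_0)\big]-xBT_1-yAT_2,
\]
where $T_1=\mu_0D_1(D_1-D_2)$ and $T_2=\mu_0D_2(D_2-D_1)$.

As $\sigma\ge\frac52$, we have $0\le A\le x^{5/2}-x^3\le x^2y/2$, and likewise $0\le B\le xy^2/2$. Thus $A+B\le q/2$. By \eqref{convex}, the first term is at least $-\frac12|R|(|P|+|Q|)$.

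We also have $xB,yA\le q^2/2$, so it suffices to show $q^2\big((T_1)_++(T_2)_+\big)\le M$. If $T_1,T_2\ge0$, the left side is $R^2$. If $T_1<0$, then $D_1D_2>0$, and
\[
T_2=\mu_1D_2^2-\mu_2D_1D_2\le Q^2/y^2 .
\]
The case $T_2<0$ is symmetric.
\end{proof}

Since $q_-/q_+=(1-t)(1+t)^2\le1+q_-$, we have $q_+^\delta-q_-^\delta\ge-\delta q_-^{1+\delta}$. By \eqref{transfer} and Lemma \ref{lem:point},
\[
\iint q^{\delta-1}\mathcal B[\Gamma]\ge-\delta\iint q^\delta(y\Gamma_{01}+x\Gamma_{02})\ge-\frac16\iint q^{\delta-2}M .
\]
Completing squares shows that $S-\frac12|R|(|P|+|Q|)$ is at least each of $\frac78R^2$, $\frac{14}{15}P^2$ and $\frac{14}{15}Q^2$. As $\frac78-\frac12-\frac16>\frac15$, we conclude that
\begin{equation}\label{three}
\iint q^{\delta-2}\big(S+N+q\mathcal B[\Gamma]\big)\ge\frac15\iint q^\delta\Gamma_{12}=\frac25\int_0^\infty q_+^{1+\delta}\,\overline\Gamma\,du .
\end{equation}

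\subsection{Estimating the last term}
The function $\Phi(q)=q^{\delta-1}(1-x^\sigma-y^\sigma)$ depends on $q$ alone. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:fourier}
There is $c_\gamma>0$ such that, for all real $\tau\ne0$,
\[
\int_0^\infty\big(\Phi(q_+)-\Phi(q_-)\big)\cos(\tau u)\,du\ge c_\gamma\min(\tau^2,\tau^{-2}).
\]
\end{lemma}

Let $v=\mu^{3/2}$, so that $\overline{\Gamma^*}$ is the autocorrelation of $v$. Since $\int\phi=0$, we have $|\widehat\phi(\tau)|^2\lesssim\min(\tau^2,\tau^{-2})$. By \eqref{transfer}, Lemma \ref{lem:fourier} and Plancherel's theorem,
\begin{equation}\label{last}
\iint\frac{\Phi(q)}q\,\mathcal B[\Gamma^*]\,dxds\ge c\int\min(\tau^2,\tau^{-2})|\widehat v|^2d\tau\ge c'\int|v_\phi|^2ds .
\end{equation}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:J}]
Nonnegativity follows from \eqref{JI}, \eqref{decomp}, \eqref{three} and \eqref{last}. Let $\phi$ be supported in $[-\ell,\ell]$, and put $K=[s-\ell,s+\ell]$. Then
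\[
\mu_\phi(s)\int_Kv-v_\phi(s)\int_K\mu=\iint_{K^2}\phi(s'-s)\mu(s')\mu(s'')\big(\sqrt{\mu(s'')}-\sqrt{\mu(s')}\big)ds'ds'' .
\]
By Cauchy--Schwarz, the right side is at most $C\big(\int_K\mu\big)\big(\iint_{K^2}\Gamma\big)^{1/2}$ in absolute value. Also $\int_Kv\gtrsim(\int_K\mu)^{3/2}$. Therefore
\[
|\mu_\phi(s)|^3\lesssim|\mu_\phi(s)|^2\int_K\mu\lesssim|v_\phi(s)|^2+\iint_{K^2}\Gamma .
\]
Integrate in $s$, and use \eqref{three} and \eqref{last}.
\end{proof}

\section{The Kolmogorov--Zakharov law for $\frac23<\beta<1$}\label{sec:KZ}
From now on $\delta=\frac{1-\beta}2$ and $\sigma=\frac{3+3\beta}2$. With $y=1-x$, define
\[
\kappa_\beta=\int_0^1(xy)^{\beta-\sigma}(1-x^\sigma-y^\sigma)\Big(x\log\frac1x+y\log\frac1y\Big)dx\in(0,\infty).
\]

\begin{theorem}\label{thm:KZ}
Let $\frac23<\beta<1$ and $0\ne f_0\in\mathcal S$. Let $f^\eta$ be the global solution of \eqref{iso} with viscosity $\eta>0$. Every sequence $\eta\to0$ has a subsequence along which $g^\eta(t)$ converges weakly in $L^1$ for all $t\ge0$. Every such limit is an $L^1$ solution, agrees with the strong solution on $[0,T^*)$, and has the following properties.
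\begin{enumerate}
\item There is $0\le\varepsilon\in L^{3/2}_{\rm loc}([0,\infty))$ with $\int_0^\infty\varepsilon=E(0)$ such that, along the subsequence,
\[
\lim_{\eta\to0}\eta\int_0^t\!\!\int x^2g^\eta=E(0)-E(t)=\int_0^t\varepsilon\qquad\text{for all }t .
\]
\item For all $T>0$ and $0<r_1<r_2$,
\[
\lim_{R\to\infty}\int_0^T\bigg|\int_{r_1}^{r_2}\bigg(R^\sigma f(t,Rx)-\Big(\frac{\varepsilon(t)}{\kappa_\beta N_\beta(t)}\Big)^{1/2}x^{-\sigma}\bigg)dx\bigg|^2dt=0 .
\]
\end{enumerate}
\end{theorem}

\subsection{Set-up}
Fix $T$; constants may now depend on it. We first work with $f^\eta$ and omit the superscript. Choose $z_0\ge1$ so that $f_0$ has mass in $(0,z_0/4)$. Lemma \ref{lem:long} gives $m_0\gtrsim1$ on $[0,T]$. By \eqref{M2} and the bound on $N_0$,
\begin{equation}\label{L2t}
\sup_{j\in\mathbb Z}\|M_j\|_{L^2(0,T)}\lesssim1,\qquad\|N_s\|_{L^2(0,T)}\lesssim1\quad\text{for }0\le s<\tfrac{3\beta}2 .
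\end{equation}
Since $\beta<1$, this covers $s=2\beta-\frac12$.

For $\gamma\in[\frac23,\beta]$, let $b=b(\gamma)$ be as in \eqref{exps}. Put $p(t)=\min(t^2,t^{\beta-1})$ and
\[
\mathcal Y_b=\int x^{b+\frac12}f^2dx,\qquad\mathcal D_b=\iint x^bp(y/x)F(x)^2F(y)\,dxdy .
\]
Let $\mathcal D_b^>$ be the part of $\mathcal D_b$ where $x,y\ge2z_0$, and let $G_z(X)=F(X+z)$.

\subsection{Reduction to three waves}
\begin{lemma}\label{lem:reduce}
Uniformly in $\gamma\in[\frac23,\beta]$,
\begin{equation}\label{lyap}
\tfrac12\mathcal Y_b'+\int_0^\infty z^\beta g(z)J_\gamma[G_z]\,dz+c(\beta-\gamma)\mathcal D_b^>\lesssim\mathcal D_{b+\beta-1}+N_{2\beta-1/2}^2\,\mathcal Y_b .
\end{equation}
\end{lemma}
\begin{proof}
We have $\frac12\mathcal Y_b'\le\int x^{b+1/2}(f\mathcal G-\nu f^2)$. In \eqref{nu}, if $z>x$ then $-L\lesssim\sqrt x\,y^{\beta-1}z$. This region contributes at most
\[
Cx^\beta\iint_{x<z<y}y^{2\beta-\frac32}z^{\beta+\frac12}gg\lesssim N_{2\beta-1/2}^2
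\]
to $-\nu$, which accounts for the last term of \eqref{lyap}. If $z<x$, put $X=x-z$ and $Y=y-z$. Then $L=\sqrt z\,[(x+Y)^\beta+S_z(X-Y)]$, where
\[
S_z(\xi)=\operatorname{sgn}(\xi)\big[(|\xi|+z)^\beta-z^{-\frac12}(z-|\xi|)_+^{\beta+\frac12}\big].
\]
In the gain term we symmetrize and call $z$ the smallest frequency. The other three are then $X+z$, $Y+z$ and $Z+z$, with $Z=X+Y$. So the remaining terms equal $\int z^\beta g(z)\mathcal J_z\,dz$, where, with $G=G_z$,
\begin{align*}
\mathcal J_z={}&\iint\big[(X+z)^b+(Y+z)^b+(Z+z)^b+z^b\big]G(X)G(Y)G(Z)\\
&-2\iint x^{b-\beta}\big[(x+Y)^\beta+S_z(X-Y)\big]G(X)^2G(Y).
\end{align*}
Write the first bracket as $X^b+Y^b+Z^b+e(X,Y)$, with $e\ge0$. In the term with $e$, restrict by symmetry to $Y<X$ and use $2G(X)G(Z)\le G(X)^2+G(Z)^2$. This gives
\begin{equation}\label{Jz}
\mathcal J_z+J_\gamma[G]+2\iint X^b(k_\beta-k_\gamma)(Y/X)\,G(X)^2G(Y)\le\iint r\,G(X)^2G(Y),
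\end{equation}
\[
r=e(X,Y)\1_{Y<X}+e(X-Y,Y)\1_{2Y<X}+2X^bk_\beta(Y/X)-2x^{b-\beta}\big[(x+Y)^\beta+S_z(X-Y)\big].
\]
We claim that $r\lesssim x^b(z/x)^\beta p(y/x)$.
\begin{itemize}
\item Let $y\le x/4$, and put $\Psi(x,Y)=(x+Y)^b+2x^b+(x-Y)^b-2x^bk_\beta(Y/x)$. Then
\[
r=\Psi(x,Y)-\Psi(X,Y)+2(y^b-Y^b+z^b).
\]
Now $\Psi$ is $x^b$ times a smooth even function of $Y/x$ that vanishes at $0$. Since $b\ge3$, we get $r\lesssim zx^{b-3}y^2$.
\item Let $x/4<y<4x$. Then $e\lesssim zx^{b-1}$ and $|S_z(\xi)-\operatorname{sgn}(\xi)|\xi|^\beta|\le2z^\beta$. So $r\lesssim x^{b-\beta}z^\beta$.
\item Let $y\ge4x$. The terms with $e$ vanish. With $\Delta(Y)=(Y+X)^\beta-(Y-X)^\beta$, we have
\[
r\le2x^{b-\beta}(\Delta(Y)-\Delta(y))\lesssim x^{b-\beta+1}zy^{\beta-2}.
\]
\end{itemize}
This proves the claim. Since $x^{-\beta}\int_0^xz^{2\beta}g\le x^{\beta-1}E$, the right side of \eqref{Jz} contributes $O(\mathcal D_{b+\beta-1})$.

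It remains to show $k_\beta-k_\gamma\gtrsim(\beta-\gamma)p$, for then the range $z\le z_0$ produces the term $\mathcal D_b^>$. For $t\ge2$, use $k_\gamma(t)=\int_{t-1}^{t+1}\gamma\xi^{\gamma-1}d\xi$. For $t\le2$, let $l(\xi)=\xi^\gamma\log\xi$, so that
\[
\partial_\gamma k_\gamma(t)=l(1+t)+\operatorname{sgn}(1-t)\,l(|1-t|).
\]
This is at least $l(2)$ when $1\le t\le2$. It is $\gtrsim t^2$ when $t\le1$, because $l(1)=0$ and $l''=\xi^{\gamma-2}(2\gamma-1-\gamma(1-\gamma)\log\xi)\gtrsim1$ on $(0,2]$.
\end{proof}

\subsection{Estimates uniform in the viscosity}
Let $\mu(t,s)=e^{\sigma s}f(t,e^s)$.

\begin{lemma}\label{lem:unif}
For all small $\lambda>0$ and all $\phi\in C_c^\infty(\R)$ with $\int\phi=0$,
\begin{equation}\label{unif}
\sup_{[0,T]}\mathcal Y_{b(\beta)}\lesssim1,\qquad\lambda\sum_{j\ge0}2^{-\lambda j}\int_0^TM_j^3\,dt\lesssim1,\qquad\int_0^T\!\!\int_0^\infty|\mu_\phi|^3dsdt\le C_\phi .
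\end{equation}
The constants do not depend on $\lambda$.
\end{lemma}
\begin{proof}
Let $R_0\ge2z_0$. The part of $\mathcal D_{b+\beta-1}$ where $x\le R_0$ or $y\le2z_0$ is at most $C(R_0)\mathcal Y_b$. Indeed $\int F=N_{\beta-1/2}\lesssim1$ and $p\le1$, while $p(y/x)\lesssim x^{-2}$ for $y\le2z_0$.

Fix $\gamma_0\in[\frac23,\beta)$ with $b_0:=b(\gamma_0)\ge b(\beta)+\beta-1$. For $\gamma=\gamma_0$, the rest of $\mathcal D_{b_0+\beta-1}$ is at most $R_0^{\beta-1}\mathcal D_{b_0}^>$. For large $R_0$ it is absorbed by the left side of \eqref{lyap}. Theorem \ref{thm:J}, \eqref{L2t} and Gronwall's lemma give $\int_0^T\mathcal D^>_{b_0}\lesssim1$.

For $\gamma\in[\gamma_0,\beta]$ we have $\mathcal D_{b+\beta-1}\lesssim\mathcal D^>_{b_0}+\mathcal Y_b$. A second application of Gronwall's lemma gives, uniformly in $\gamma$,
\[
\sup_{[0,T]}\mathcal Y_b+\int_0^T\!\!\int z^\beta g(z)J_\gamma[G_z]\,dzdt+(\beta-\gamma)\int_0^T\mathcal D_b^>\lesssim1 .
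\]
This contains the first bound. For the second, take $\lambda=\frac32(\beta-\gamma)$. Cauchy--Schwarz on dyadic squares gives $\mathcal D_b^>\gtrsim\sum_{2^j\ge2z_0}2^{-\lambda j}M_j^3$.

For the third, take $\gamma=\beta$ and apply Theorem \ref{thm:J} to $G_z$ with $z\le z_0$. The corresponding average is $\int\omega_s(x-z)F(x)\,dx$, where $\omega_s(X)=X^{1-\delta}\phi(\log X-s)$. As $|\omega_s'|\lesssim e^{-\delta s}$, it differs from $\mu_\phi(t,s)$ by $O(e^{-\delta s})$. We conclude using $m_0\gtrsim1$.
\end{proof}

\subsection{The vanishing viscosity limit}
For $r\le1$, the definition of $\mathcal G$ and \eqref{nucrude} give
\[
\frac d{dt}\int_0^rg^\eta\lesssim r^{\beta+\frac12}N_{\beta-1/2}^3+r^\beta(1+N_{2\beta-1/2}).
\]
So the mass near $0$ is uniformly small. With the bounds on $\mathcal Y_{b(\beta)}$ and $E$, this makes $\{g^\eta(t)\}$ weakly relatively compact in $L^1$. By \eqref{freq} and \eqref{L2t}, $\partial_tg^\eta$ is bounded in $L^2(0,T;L^1)$. A diagonal argument gives a subsequence that converges weakly for every $t$.

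Tensor powers also converge weakly in $L^1$. For bounded $\varphi$, the kernel in \eqref{weak} is $O(x^{2\beta-1/2}y^{\beta-1/2}z^\beta)$. The contribution of large $x$ is uniformly small, by \eqref{L2t} with some $s>2\beta-\frac12$. Hence the limit is an $L^1$ solution. By lower semicontinuity it satisfies \eqref{L2t} and \eqref{unif}.

Since $b(\beta)>\frac72$, Cauchy--Schwarz and the first bound in \eqref{unif} show that the energy at large $x$ is uniformly small. Thus $E^\eta(t)\to E(t)$, which is the first equality in (1).

Finally, let $h$ be the difference between $f^\eta$ and the strong inviscid solution, on a compact subinterval of $[0,T^*)$. As long as $\int w|h|\sqrt x\le1$, the quantity $\Lambda$ for $f^\eta$ is bounded. Lemma \ref{lem:apriori} and \eqref{stab} then give $\int w|h|\sqrt x\le C\eta$. By continuity this holds on the whole subinterval for small $\eta$, so the limit extends the strong solution.

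\subsection{Estimating the dissipation}
From now on $f$ is the limit. By Lemma \ref{lem:H}, for $2^j\le R<2^{j+1}$,
\begin{equation}\label{Piup}
\Pi_R\lesssim\int_{R/2}^\infty x^{2\beta-\frac12}g\,dx\int_0^\infty y^{\beta-\frac12}\min(y,R)g\,dy\lesssim\Big(\sum_{i\in\mathbb Z}2^{-\delta|i-j|}M_i\Big)^2 .
\end{equation}
With \eqref{unif}, this gives $\lambda\sum_{j\ge0}2^{-\lambda j}\int_0^T\Pi_{2^j}^{3/2}\lesssim1$ for all small $\lambda$. Hence a subsequence of $\Pi_{2^j}$ is bounded in $L^{3/2}(0,T)$. Passing to the limit in \eqref{flux} along it, we find that $E$ is absolutely continuous, with $\varepsilon:=-E'\in L^{3/2}(0,T)$. Theorem \ref{thm:high} completes the proof of (1).

\subsection{Conclusion of the proof}
All norms below are taken over a fixed bounded time interval.

\underline{The spectrum is locally a power law.} Let $\int\phi=0$. We have $\partial_s\mu_\phi=-\mu_{\phi'}$. So the last bound in \eqref{unif}, applied to $\phi$ and $\phi'$, gives $\|\mu_\phi(\cdot,s)\|_{L^3}\to0$ as $s\to\infty$.

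Fix $0\le\psi\in C_c^\infty(\R)$ with $\int\psi=1$, and put $u_R(t)=\mu_\psi(t,\log R)$. By \eqref{L2t}, $u_R$ is bounded in $L^2$. For every $\phi\in C_c^\infty(\R)$ we obtain
\begin{equation}\label{flat}
\Big\|\mu_\phi(\cdot,\log R)-u_R\int\phi\Big\|_{L^2}\longrightarrow0\qquad\text{as }R\to\infty .
\end{equation}
Since $\mu\ge0$, approximation from above and below extends \eqref{flat} to compactly supported Riemann integrable $\phi$. It remains to prove that $\kappa_\beta N_\beta u_R^2\to\varepsilon$ in $L^1$.

\underline{Evaluation of the flux.} Let $H$ be the kernel $H_\varphi$ for $\varphi=(x-1)_+$. Rescaling gives
\[
\Pi_R=2\int z^\beta g(z)\iint_{z/R<y<x}(xy)^{\delta-2}H(x,y,z/R)\,\mu(t,\log Rx)\mu(t,\log Ry)\,dxdy\,dz .
\]
By the estimate leading to \eqref{Piup} and by \eqref{L2t}, we may insert a continuous cutoff to a large compact set of $(x,y)\in(0,\infty)^2$. The error in $L^1$ is small uniformly in $R$. We may also restrict to $z\le\sqrt R$, since $\int_{\sqrt R}^\infty z^\beta g\le R^{-\delta}E$.

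On what remains, $H(x,y,z/R)$ converges uniformly to
\[
H(x,y,0)=(x+y)^\beta D(x,y)-(x-y)^\beta D(x-y,y),
\]
where $D(x,y)=\min(x,1)+\min(y,1)-\min(x+y,1)$. The symmetric extension of this kernel is continuous. We approximate it uniformly by sums of tensor products and apply \eqref{flat}. The resulting constant is
\[
2\iint_{y<x}(xy)^{\delta-2}H(x,y,0)=\iint(XYZ)^{\delta-2}(Z^\sigma-X^\sigma-Y^\sigma)D(X,Y)\,dXdY=\kappa_\beta .
\]
Here $Z=X+Y$, and each term converges absolutely. The last equality uses $\int_0^\infty D(xZ,yZ)Z^{-2}dZ=-x\log x-y\log y$ for $x+y=1$. Therefore
\begin{equation}\label{closure}
\|\Pi_R-\kappa_\beta N_\beta u_R^2\|_{L^1}\longrightarrow0 .
\end{equation}
By \eqref{flat} and \eqref{closure}, $\|\Pi_{rR}-\Pi_R\|_{L^1}\to0$ for each fixed $r>0$.

\underline{Absence of fast oscillations in time.} We have $u_R=\int\varphi_Rg$, where
\[
\varphi_R(x)=x^{3\beta/2}\psi(\log(x/R))=-\int\varphi_R''(r)\min(x,r)\,dr .
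\]
Since $\int\varphi_R''=0$, identity \eqref{flux} gives $u_R'=\int\varphi_R''(r)(\Pi_r-\Pi_R)\,dr$. As $\int|\varphi_R''|\lesssim R^\theta$, dominated convergence shows that $\|u_R'\|_{L^1}=o(R^\theta)$.

We can therefore choose $h=h(R)\to0$ with $hR^\theta\to\infty$ and $h\|u_R'\|_{L^1}\to0$. Then the oscillation of $u_R$ on $[t,t+h]$ tends to $0$ in $L^1_t$. Let $\mathcal A_h$ denote the average over $[t,t+h]$. The function $N_\beta$ is continuous and positive, and $u_R$ is bounded in $L^2$. With \eqref{closure}, we deduce that
\begin{equation}\label{meas}
\mathcal A_h\Pi_R-\kappa_\beta N_\beta u_R^2\longrightarrow0\qquad\text{in measure}.
\end{equation}

\underline{Identification of the amplitude.} Let $e_R=\int(x-R)_+g$. By \eqref{flux} we have $\Pi_R=\varepsilon+e_R'$, and by \eqref{L2t} we have $\|e_R\|_{L^2}\lesssim R^{-\theta}$. Hence
\[
\|\mathcal A_h\Pi_R-\mathcal A_h\varepsilon\|_{L^2}\lesssim(hR^\theta)^{-1}\longrightarrow0 .
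\]
With \eqref{meas}, this shows that $\kappa_\beta N_\beta u_R^2\to\varepsilon$ in measure. The integrals over $(0,T)$ also converge, by \eqref{closure} and \eqref{flux}. Scheff\'e's lemma gives convergence in $L^1$. Thus $u_R\to(\varepsilon/\kappa_\beta N_\beta)^{1/2}$ in $L^2$, and (2) follows from \eqref{flat}. \qed

\appendix
\section{Proof of Lemma \ref{lem:fourier}}\label{app}

\underline{Reduction to rational functions.} For $q\in\mathbb C\setminus(-\infty,0]$, the roots $x,y$ of $\xi^2-\xi+q$ avoid $(-\infty,0]$. Being symmetric in these roots, $\Phi$ is holomorphic there, and $|\Phi(q)|\lesssim|q|^\delta+|q|^{(1-\delta)/2}$.

At $q=-\lambda+i0$, with $\lambda=\xi(1+\xi)$ and $\xi>0$,
\[
\Phi=\lambda^{\delta-1}e^{i\pi\delta}\big[(1+\xi)^\sigma-1+\xi^\sigma e^{i\pi\sigma}\big].
\]
The bracket has positive real part and nonnegative imaginary part, so $\operatorname{Im}\Phi>0$. Cauchy's formula for $\Phi(q)/q$ gives
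\[
\Phi(q)=\int_0^\infty\frac q{q+\lambda}\,\frac{\operatorname{Im}\Phi(-\lambda+i0)}{\pi\lambda}\,d\lambda .
\]
It is therefore enough to fix $\lambda>0$, put
\[
k(u)=\frac{q_+}{q_++\lambda}-\frac{q_-}{q_-+\lambda}=\frac{\lambda(q_+-q_-)}{(q_++\lambda)(q_-+\lambda)},\qquad\widehat k(\tau)=\int_0^\infty k(u)\cos(\tau u)\,du,
\]
and prove $\widehat k(\tau)\ge c_\lambda\min(\tau^2,\tau^{-2})$ for $\tau>0$. Recall that $t=e^{-u}$, and note that
\begin{equation}\label{diff}
q_--q_+=\frac{t^2(1-t-t^2)}{(1+t)^2}.
\end{equation}

\underline{The range $0<\tau\le4$.} The substitutions used for \eqref{transfer} show that $\int_0^\infty k=0$. Hence
\[
\frac{(\frac14+\lambda)^2}\lambda\,\widehat k(\tau)=\int_0^\infty\rho\,(q_--q_+)(1-\cos\tau u)\,du,\qquad\rho=\frac{(\frac14+\lambda)^2}{(q_++\lambda)(q_-+\lambda)} .
\]
Since $q_\pm\le\frac14$, we have $1\le\rho\le(16q_+q_-)^{-1}$.

The integrand can be negative only for $u<\frac12$. There $\frac1{1-t}\le\frac1u+\frac12+\frac u{12}\le\frac1u+t$, so
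\[
\frac1{q_-}-\frac1{q_+}=\frac1{1-t}-2-t\le\frac1u-2 .
\]
The integral of the negative part is thus at most $\frac{\tau^2}{32}\int_0^{1/2}(u-2u^2)\,du=\frac{\tau^2}{768}$.

On $\frac14\le t\le\frac12$ the function \eqref{diff} is log-concave in $t$. Its endpoint values show that it is at least $\frac{11}{400}$. Moreover $(1-\cos v)/v^2$ decreases on $(0,2\pi)$, and $4\log4<2\pi$. So the integral of the positive part is at least
\[
\frac{11}{400}\cdot\frac{\tau^2}{16}\int_{\log2}^{\log4}(1-\cos4u)\,du>\frac{11}{400}\cdot\frac{\tau^2}{16}\cdot\frac9{10}>\frac{\tau^2}{650}.
\]
This proves the bound in this range.

\underline{The range $\tau\ge4$.} The function $k$ is holomorphic near the half-strip $\operatorname{Re}u\ge0$, $0\le\operatorname{Im}u\le\frac\pi3$, and decays exponentially in it. At $u=iv$, $q_+$ is real, $\operatorname{Im}q_-=\sin2v-\sin v\ge0$ and $|q_-|\le v$. Shifting the contour in $\operatorname{Re}\int_0^\infty ke^{i\tau u}du$ gives
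\begin{equation}\label{shift}
\widehat k(\tau)\ge\int_0^{\pi/3}\frac{\lambda(\sin2v-\sin v)}{(v+\lambda)^2}e^{-\tau v}dv-e^{-\pi\tau/3}\int_0^\infty|k(u+i\pi/3)|\,du .
\end{equation}
Let $I_\lambda=\int_0^1\lambda v(v+\lambda)^{-2}dv$. On $(0,1)$ we have $\sin2v-\sin v\ge v(1-\frac76v^2)_+$. Apply Chebyshev's inequality for decreasing functions, with the probability measure $2v\,dv$. The first term of \eqref{shift} is at least
\[
2I_\lambda\int_0^\infty\Big(v-\frac76v^3\Big)e^{-\tau v}dv=2I_\lambda(\tau^{-2}-7\tau^{-4})\ge\frac98I_\lambda\tau^{-2}.
\]

In the second term, $t=re^{-i\pi/3}$ with $0<r\le1$. Then $|1-t|\ge\frac{\sqrt3}2$, $|1+t|\ge1$ and $|1-t-t^2|\le2$. Both $q_\pm$ have argument in $[-\frac\pi3,0]$, so $|q_\pm+\lambda|\ge\frac{\sqrt3}2(|q_\pm|+\lambda)$. By \eqref{diff},
\[
|k(u+i\pi/3)|\le\frac{16}{3\sqrt3}\,\frac{\lambda r^2}{(r+\lambda)^2}.
\]
The last integral in \eqref{shift} is therefore at most $3.1\,I_\lambda$. Since $\tau^2e^{-\pi\tau/3}<\frac14$ for $\tau\ge4$, we obtain $\widehat k(\tau)\ge\frac14I_\lambda\tau^{-2}$. \qed

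\end{document}
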